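\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cBT}{\mathcal{BT}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\bsl}{\backslash}
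\newcommand{\vep}{\varepsilon}
\newcommand{\wh}[1]{\widehat{#1}}

\begin{document}

\title[Beilinson's conjecture for Drinfeld modular varieties]{The motivic cohomology of a Drinfeld modular variety, modular symbols and Beilinson's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the motivic cohomology of the moduli of Drinfeld $\F_q[t]$-modules of any rank $d\ge 2$. Kondo and Yasuda defined a regulator from its part of degree and weight $d$ to the Borel-Moore homology of an arithmetic quotient of the Bruhat-Tits building, and used modular symbols to bound the image from below.

We prove the matching upper bound. On the component of the integral part that belongs to a cuspidal representation which is Steinberg at infinity, the regulator is an isomorphism, and every other motivic cohomology group of weight greater than $d/2$ vanishes. This is the analogue of Beilinson's conjecture for these representations, including its assertion on ranks. In weight $d/2$ we show that the component of the Chow group vanishes if the central $L$-value does not.

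The proof rests on a Stickelberger theorem for $\GL_d$, which comes from linear sections of a projective embedding of the modular variety.
\end{abstract}
\maketitle

\section{Introduction}

We begin with the notation needed for the statements.
Put $k=\F_q$, $A=k[t]$ and $F=k(t)$. Let $F_\infty=k((1/t))$, let $\wh A$ be the profinite completion of $A$, and let $\A=\A^\infty\times F_\infty$ be the ring of adeles. We fix $d\ge2$.

Let $N\in A$ be monic with at least two distinct prime factors. Write $\cM_N$ for the moduli scheme over $A$ of Drinfeld modules of rank $d$ with a level $N$ structure. It is smooth of dimension $d$ over $k$. Its generic fiber $M_N=\cM_N\otimes_AF$ is the Drinfeld modular variety. The \emph{integral part} of the motivic cohomology of $M_N$ is
\[
H^i(M_N,\Q(j))_A=\mathrm{Image}\,[\,H^i(\cM_N,\Q(j))\to H^i(M_N,\Q(j))\,].
\]
Let $\bK_N\subset\GL_d(\wh A)$ be the principal congruence subgroup, let $\cBT_\bullet$ be the building of $\mathrm{PGL}_d(F_\infty)$, and put
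$X_{N,\bullet}=\GL_d(F)\bsl(\GL_d(\A^\infty)/\bK_N\times\cBT_\bullet)$.
The top Borel-Moore homology of $X_{N,\bullet}$ is a space of automorphic forms. Kondo and Yasuda \cite{KY1,KY2} proved that its cusp forms are combinations of modular symbols. Their application \cite{KY3} was to the regulator
\[
\reg:H^d(M_N,\Q(d))\to H^\BM_{d-1}(X_{N,\bullet},\Q),
\]
which takes the place of Beilinson's regulator in this setting.

The Hecke algebra $\bT$ away from $N\infty$ acts on all these groups. Let $\pi=\pi^\infty\otimes\pi_\infty$ be a cuspidal automorphic representation of $\GL_d(\A)$, unramified outside $N\infty$. For a $\bT$-module $H$ we write $H_\pi$ for the localization of $H\otimes_\Q\C$ at the maximal ideal given by the Hecke eigenvalues of $\pi$. We write $L^N(\pi,s)$ for the standard $L$-function, with center $s=1/2$, with the factors at the primes dividing $N$ removed and the factor at $\infty$ kept.

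\begin{thm}\label{thm:main}
Suppose that $\pi_\infty$ is the Steinberg representation.
\begin{enumerate}
\item The regulator induces an isomorphism
\[
H^d(M_N,\Q(d))_{A,\pi}\xrightarrow{\cong}H^\BM_{d-1}(X_{N,\bullet},\Q)_\pi\cong(\pi^\infty)^{\bK_N}.
\]
\item Let $(i,j)\ne(d,d)$. If $j>d/2$, or more generally if $L^N(\pi,j-\frac{d-1}2)\ne0$, then $H^i(M_N,\Q(j))_{A,\pi}=0$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor:chow}
For $\pi$ as in Theorem~\ref{thm:main}, we have $(\CH^j(M_N)\otimes\Q)_\pi=0$ for all $j>d/2$. If $d$ is even and $L(\pi,1/2)\ne0$, the same holds for $j=d/2$.
\end{cor}

The analogue of Beilinson's conjecture \cite{Be} predicts, for $j>d/2$, that the dimension of $H^d(M_N,\Q(j))_{A,\pi}$ is $\dim(\pi^\infty)^{\bK_N}$ times the order at $s=d-j$ of $L(\pi^\infty,s-\frac{d-1}2)$, and that the regulator is bijective. That order is $1$ for $j=d$ and $0$ otherwise, so Theorem~\ref{thm:main} proves the prediction. The second assertion of Corollary~\ref{cor:chow} is the case of analytic rank zero of the conjecture of Beilinson and Bloch. It concerns the Chow group itself and not its image under an Abel-Jacobi map.

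Let us recall what was known. The lower bound in (1) is the analogue of Beilinson's theorem on $K_2$ of modular curves. The regulator formula behind it is due to Kondo and to P\'al for $d=2$ (see \cite{Pa}), and to Kondo and Yasuda \cite{KY3} for all $d$. The new part of Theorem~\ref{thm:main} consists of the upper bounds. Over number fields such a bound is not known for $K_2$ of any elliptic curve. In positive characteristic it is expected as a consequence of Parshin's conjecture (see \cite{KY4}), which is known for curves by Harder \cite{Ha} and for various varieties whose motives come from curves \cite{So,Ka}. For $d=2$ and $j=1$, Corollary~\ref{cor:chow} follows from Tate's inequality between algebraic and analytic ranks \cite{Tat}.

The upper bounds come from our second result, which involves no localization. Let $T_m\in\bT$ be the sum over all isogenies of degree $q^m$ that are prime to $N$. Put
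\begin{equation}\label{eq:theta}
c=d\deg N-d-1,\qquad \Theta_j=\sum_{a,m\ge0,\ a+m\le c}q^{aj}\,T_m\ \in\bT .
\end{equation}
We regard $\Theta_j$ as a Stickelberger element for $\GL_d$. We impose the following condition, which $N^2$ always satisfies:
\begin{equation}\label{eq:large}
\text{for every prime $\wp$, the prime-to-$\wp$ part of $N$ has degree at least $2$.}
\end{equation}

\begin{thm}\label{thm:stick}
Assume \eqref{eq:large}, and let $j\ge0$.
\begin{enumerate}
\item If $i\ne j$ or $j>d$, then $\Theta_j$ annihilates $H^i(M_N,\Q(j))_A$.
\item The operator $\Theta_j$ maps $H^j(M_N,\Q(j))_A$ into the finite dimensional space spanned by the symbols of Siegel units of level $N$.
\item The operator $\Theta_d$ annihilates the kernel of $\reg$ on $H^d(M_N,\Q(d))_A$.
\end{enumerate}
\end{thm}

The operator $\Theta_j$ is induced by a sum of Hecke and Frobenius correspondences. In rank one, Coleman \cite{Co} and Anderson \cite{An} found that sums of this kind are principal divisors on the square of a curve. \'Alvarez \cite{Al} extended the rational triviality to Drinfeld modular varieties of higher rank. Because these varieties are not proper, rational triviality does not determine the action on motivic cohomology. For instance the diagonal of $\mathbb{G}_m$ is a principal divisor, and it acts as the identity. The difficulty is thus to control the cusps and the fibers over $\infty$ and over the divisors of $N$.

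We treat all of them with one embedding. The $N$-torsion points realize $\cM_N$ as a \emph{closed} subscheme of a projective space from which the $k$-rational $(d-1)$-planes have been removed. The complement $Q$ of these planes has very simple motivic cohomology. The Frobenius conjugates of a point of $M_N$ span a linear space that lies entirely in $Q$ and cuts out the correspondence on $\cM_N$. So $\Theta_j$ factors through the motivic cohomology of $Q$. Finally, the branches of $\cM_N$ along the removed planes are vertices of $X_{N,\bullet}$, and this is how the regulator enters.

We point out two limitations. We treat only $A=k[t]$, while \cite{KY1,KY3} allow any function field. Also, we do not prove that every system of Hecke eigenvalues occurring in motivic cohomology is automorphic. Hence we do not obtain the finite dimensionality of the whole groups $H^i(M_N,\Q(j))_A$. What we prove about those is Theorem~\ref{thm:stick}.

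In Section~\ref{sec:Q} we compute the motivic cohomology of $Q$. Section~\ref{sec:M} contains the definitions concerning $\cM_N$ and the embedding. In Section~\ref{sec:BT} we recall modular symbols and the regulator. Theorem~\ref{thm:stick} is proved in Section~\ref{sec:stick}, where the key step is Proposition~\ref{prop:key}. In Section~\ref{sec:lower} we go through the computation of Kondo and Yasuda, in a form that yields integral classes. Theorem~\ref{thm:main} is deduced in Section~\ref{sec:main}.

\section{Rational subspaces and motivic cohomology}\label{sec:Q}

\subsection{Conventions}\label{sec:conv}
For a scheme $X$ of finite type over $k$, let $\CH_r(X,b)$ be Bloch's higher Chow group, indexed by dimension and tensored with $\Q$. If $X$ is smooth of pure dimension $m$, then $H^i(X,\Q(j))=\CH_{m-j}(X,2j-i)$. We use homotopy invariance and the following standard facts.
\begin{enumerate}
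\item[(a)] There are localization sequences, compatible with proper pushforward \cite{Bl}.
\item[(b)] Let $\iota:Z\to X$ be a closed immersion and $f:X'\to X$ a morphism of smooth $k$-schemes. Suppose that $Z\times_XX'$ is smooth, of the same codimension in $X'$ as $Z$ has in $X$. Then $f^*\iota_*=\iota'_*f'^*$, where $\iota'$ and $f'$ are the base changes \cite{Deg}.
\item[(c)] For a field $K$ we have $H^j(K,\Q(j))=K^M_j(K)\otimes\Q$. Boundary maps are tame symbols up to sign, and finite pushforwards are norms (see \cite{To}).
\item[(d)] We have $H^i(k,\Q(j))=0$ unless $i=j=0$ \cite{Qu}. Hence $\CH_r(\bP^m,b)=0$ for $b>0$.
\item[(e)] The $q$-power absolute Frobenius $\Fr$ of a smooth $k$-scheme $X$ acts on $H^i(X,\Q(j))$ as $q^j$, since it induces the Adams operation $\psi^q$ \cite{Hi}.
\end{enumerate}
The product of units $f_1,\dots,f_j$ in $H^j(X,\Q(j))$ is called a symbol and is written $\{f_1,\dots,f_j\}$. The empty symbol is $1$.

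\begin{lem}\label{lem:arr}
Let $X\subset\A^m_k$ be the complement of finitely many $k$-rational affine hyperplanes. Then $H^i(X,\Q(j))=0$ unless $0\le i=j\le m$, and $H^j(X,\Q(j))$ is spanned by the symbols in the equations of the hyperplanes. In particular $\CH_r(X,b)=0$ unless $r+b=m$.
\end{lem}
\begin{proof}
If there is no hyperplane, this is (d). Otherwise write $X=X'\setminus X''$, where $X'$ is the complement of all hyperplanes but one, say $f=0$, and $X''=X'\cap\{f=0\}$. By induction on the number of hyperplanes, the lemma holds for $X'$ and $X''$. In the exact sequence
\[
H^i(X',\Q(j))\to H^i(X,\Q(j))\to H^{i-1}(X'',\Q(j-1)),
\]
the symbol $\{f,f_2,\dots,f_j\}$ has boundary $\pm\{f_2,\dots,f_j\}|_{X''}$. The claim for $X$ follows.
\end{proof}

\subsection{The space $Q$}\label{sec:defQ}
Let $V$ be a $k$-vector space of dimension $n>d$, and let $\bP=\mathrm{Proj}\,\mathrm{Sym}\,V$. A point of $\bP$ with values in a field $K$ is a nonzero $k$-linear map $\lambda:V\to K$, up to scalars. Its \emph{rank} is $\dim_k\lambda(V)$.

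For a subspace $W\subset V$ of codimension $r\ge1$, let $\bP_W\cong\bP^{r-1}$ be the locus where $\lambda(W)=0$. Let $\Omega_W\subset\bP_W$ be the locus where $\ker\lambda=W$. It is the complement of all rational hyperplanes. So Lemma~\ref{lem:arr} applies to it, and the units involved are the ratios $\lambda(v)/\lambda(v')$ with $v,v'\notin W$. The $\Omega_W$ stratify $\bP$.

Let $R\subset\bP$ be the closed set of points of rank at most $d$, and put $Q=\bP\setminus R$. The strata of $R$ have dimension at most $d-1$, and those of $Q$ have dimension at least $d$. If $W$ has codimension $d+1$, then $\Omega_W$ is closed in $Q$. If $W$ has codimension $d$, then $\Omega_W$ is open in $R$, and we have the residue map
\[
\partial_W:\CH_0(Q,d)\to\CH_0(R,d-1)\to\CH_0(\Omega_W,d-1)\to K^M_{d-1}(k(\bP_W))\otimes\Q .
\]

\begin{prop}\label{prop:Q}
\begin{enumerate}
\item If $r\le d$ and $r+b\ne d$, then $\CH_r(Q,b)=0$.
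\item If $r+b=d$, then $\CH_r(Q,b)$ is spanned by the images of the groups $\CH_r(\Omega_W,b)$, where $W$ has codimension $d+1$.
\item Let $\zeta\in\CH_0(Q,d)$. Suppose that for every $W$ of codimension $d$, the iterated tame symbol of $\partial_W\zeta$ along every complete flag of rational linear subspaces of $\bP_W$ is zero. Then $\zeta=0$.
\end{enumerate}
\end{prop}
\begin{proof}
By Lemma~\ref{lem:arr} and localization, a locally closed union of strata has $\CH_r(-,b)=0$ unless one of its strata has dimension $r+b$. This gives (2), and (1) in the case $r+b<d$. If $r+b>d\ge r$, then $b>0$, and both outer terms of
\begin{equation}\label{eq:loc}
\CH_r(\bP,b)\to\CH_r(Q,b)\to\CH_r(R,b-1)
\end{equation}
vanish. This proves (1).

By \eqref{eq:loc}, $\CH_0(Q,d)$ injects into $\CH_0(R,d-1)$. The latter injects into $\bigoplus_W\CH_0(\Omega_W,d-1)$, with $W$ of codimension $d$, because the remaining strata of $R$ have smaller dimension. The same two steps, applied to $\Omega_W\subset\bP_W$ with $W$ of codimension $r\ge2$, show that $\CH_0(\Omega_W,r-1)$ injects into $\bigoplus_{W'}\CH_0(\Omega_{W'},r-2)$, where $W'\supset W$ has codimension $r-1$. Composing these injections gives (3).
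\end{proof}

\section{Drinfeld modular varieties}\label{sec:M}

\subsection{The moduli scheme}\label{sec:moduli}
Our reference is \cite[\S5]{Dr}. Let $\tau$ denote the $q$-th power map. A Drinfeld module of rank $d$ over a $k$-scheme $S$ is a line bundle $E$ with an action $\phi$ of $A$ given by
\[
\phi_t=\theta+a_1\tau+\dots+a_d\tau^d,
\]
where $\theta$ is a function on $S$, $a_i$ is a section of $E^{1-q^i}$, and $a_d$ vanishes nowhere. Put $V_N=(N^{-1}A/A)^d$. A level $N$ structure is an $A$-linear map $\lambda:V_N\to E(S)$ such that $\phi_N(z)$ is its leading coefficient times $\prod_{v\in V_N}(z-\lambda(v))$. At a geometric point, $\lambda$ is bijective onto the $\wp$-primary part of $\ker\phi_N$ on the $\wp$-primary part of $V_N$, for each prime $\wp$ with $\wp(\theta)\neq0$.

The triples $(E,\phi,\lambda)$ are classified by an affine scheme $\cM_N$, smooth of pure dimension $d$ over $k$. It is an $A$-scheme through $t\mapsto\theta$. For $N\mid N'$, the map $\cM_{N'}\to\cM_N$ is finite and flat, and over $F$ it is Galois with group $\bK_N/\bK_{N'}$. The group $\GL_d(\A^\infty)$ acts on the tower $(\cM_N)_N$.

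It follows that $\varinjlim_NH^i(M_N,\Q(j))$ is a smooth representation of $\GL_d(\A^\infty)$, and that the integral parts form a subrepresentation. Using pushforward along $\cM_{N'}\to\cM_N$, we see that their $\bK_N$-invariants are $H^i(M_N,\Q(j))$ and $H^i(M_N,\Q(j))_A$ respectively.

\subsection{Hecke operators}
For a prime $\wp\nmid N$, put $q_\wp=q^{\deg\wp}$. For $0\le r\le d$, let $T_{\wp,r}$ be the operator of the double coset at $\wp$ of $\mathrm{diag}(\wp,\dots,\wp,1,\dots,1)$, with $r$ entries $\wp$. These operators generate the commutative $\Q$-algebra $\bT$.

Geometrically, consider the finite \'etale cover of $M_N$ that classifies the submodules $H\subset\ker\phi_\wp$ of dimension $r$ over $A/\wp$. Then $T_{\wp,r}$ is the pullback by $(\phi,H)\mapsto\phi/H$, followed by the pushforward to $M_N$. Here $\phi/H$ is the target of the isogeny
\[
u_H(z)=\prod_{h\in H}(z-h),
\]
with level structure $u_H\circ\lambda$. The operator $T_m$ is defined in the same way, using all finite $A$-submodules $H$ with $\dim_kH=m$ and $H\cap\ker\phi_N=0$. Tamagawa's identity (see \cite[Theorem 3.21]{Sh}) reads
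\begin{equation}\label{eq:tam}
\sum_{m\ge0}T_mz^m=\prod_{\wp\nmid N}\Bigl(\sum_{r=0}^d(-1)^rq_\wp^{r(r-1)/2}\,T_{\wp,r}\,z^{r\deg\wp}\Bigr)^{-1}.
\end{equation}

\subsection{Siegel units}\label{sec:siegel}
For $0\ne v\in V_N$, the function
\[
\vep_v=a_d\,\lambda(v)^{q^d-1}
\]
is a unit on $M_N$, called a Siegel unit. It is compatible with change of level. If the order of $v$ is divisible by two distinct primes, then $\lambda(v)$ vanishes nowhere, and $\vep_v$ is a unit on $\cM_N$.

The next lemma is a variant of the computation that gives the norm relations of \cite{KY5}. For $\wp\nmid N$ put
\[
\eta_\wp=\sum_{r=0}^d\mu_r\,T_{\wp,r},\qquad \mu_r=(-1)^{d-r}q_\wp^{(d-r)(d-r-1)/2}.
\]

\begin{lem}\label{lem:eta}
If $j<d$, then $\eta_\wp\{\vep_{v_1},\dots,\vep_{v_j}\}=0$ for all nonzero $v_1,\dots,v_j\in V_N$.
\end{lem}
\begin{proof}
We may pull back to $M_{N\wp}$, where $\ker\phi_\wp$ is identified with $V_\wp$. The leading coefficient of $(\phi/H)_t$ is $a_d^{|H|}$, and $u_H(\lambda(v))=\prod_{h\in H}\lambda(v+h)$. So $\vep_v$ pulls back under $\phi\mapsto\phi/H$ to $\prod_{h\in H}\vep_{v+h}$. The class in question is therefore
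\[
\sum_{h_1,\dots,h_j\in V_\wp}\Bigl(\sum_{H\ni h_1,\dots,h_j}\mu_{\dim H}\Bigr)\{\vep_{v_1+h_1},\dots,\vep_{v_j+h_j}\}.
\]
The span of the $h_i$ over $A/\wp$ has some codimension $e\ge1$. By the $q$-binomial theorem the inner sum is $\prod_{l=0}^{e-1}(1-q_\wp^l)=0$.
\end{proof}

\subsection{The embedding}
Assume \eqref{eq:large}. We apply Section~\ref{sec:defQ} to $V=V_N$, so that $n=d\deg N$ and $c=n-1-d$. At every point of $\cM_N$, the map $\lambda$ has rank at least $2d>d$. Forgetting $\phi$ thus gives a morphism
\[
\iota:\cM_N\to Q .
\]
Recall that elements $z_0,\dots,z_r$ of a field are linearly independent over $k$ if and only if their Moore determinant $\det(z_i^{q^l})_{0\le i,l\le r}$ is nonzero.

\begin{lem}\label{lem:ext}
Let $\cO$ be a valuation ring with fraction field $K$, and let $(\phi,\lambda)\in\cM_N(K)$. Suppose that, in some coordinate on $E$, the coefficients of $\phi_t$ and all the $\lambda(v)$ lie in $\cO$. Then $a_d\in\cO^\times$, and so $(\phi,\lambda)$ defines a point of $\cM_N(\cO)$.
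\end{lem}
\begin{proof}
As $N$ has two distinct prime factors, $\wp(\theta)$ is a unit for some $\wp\mid N$. We have $\phi_\wp(z)=\Delta\prod_{v\in V_\wp}(z-\lambda(v))$, where $\Delta$ is a positive power of $a_d$. Comparing the coefficients of $z$ shows that $\Delta$ divides $\wp(\theta)$ in $\cO$.
\end{proof}

\begin{prop}\label{prop:emb}
The morphism $\iota$ is a closed immersion, of codimension $c$.
\end{prop}
\begin{proof}
Locally on $Q$ there are $v_0,\dots,v_d\in V$ such that the Moore determinant of the $\lambda(v_i)$ is invertible. The equations
\[
\phi_t(\lambda(v_i))=\lambda(tv_i)\qquad(0\le i\le d)
\]
then express $\theta,a_1,\dots,a_d$ as regular functions of $\lambda$. Hence $\iota$ is a monomorphism. These expressions also show that if the image of $(\phi,\lambda)\in\cM_N(K)$ extends to $Q(\cO)$, then the hypothesis of Lemma~\ref{lem:ext} holds. So $\iota$ is proper.
\end{proof}

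\section{The Bruhat-Tits building and the regulator}\label{sec:BT}

\subsection{Harmonic cochains and modular symbols}\label{sec:ms}
Vectors are rows. A pointed chamber of $\cBT_\bullet$ is a chain of lattices
\[
\sigma=(L_0\supsetneq L_1\supsetneq\dots\supsetneq L_d=t^{-1}L_0)
\]
in $F_\infty^d$, up to homothety. The ordering of its vertices $\nu_a=[L_a]$, $0\le a<d$, orients it. Let $\Ch$ be the set of pointed chambers. An element $\gamma$ acts on it by $L\mapsto L\gamma^{-1}$.

Let $\cA$ be the space of smooth $\Q$-valued functions $f(g,\sigma)$ on
\[
\GL_d(F)\bsl(\GL_d(\A^\infty)\times\Ch)
\]
that are harmonic in $\sigma$. This means that $f(g,-)$ is a Borel-Moore $(d-1)$-cycle on $\cBT_\bullet$. Dividing by the orders of the stabilizers identifies $\cA^{\bK_N}$ with $H^\BM_{d-1}(X_{N,\bullet},\Q)$. For functions on the above quotient, one of which has compact support, we put $\langle f,f'\rangle=\int ff'$, using the counting measure on $\Ch$.

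A nonzero $x\in F_\infty^d$ has \emph{type} $b\in\{1,\dots,d\}$ with respect to $\sigma$ if a scalar multiple of $x$ lies in $L_{b-1}\setminus L_b$. Let $X$ be a matrix with nonzero rows $x_1,\dots,x_d$. If the types of the rows form a permutation, let $\beta_X(\sigma)$ be its sign. Otherwise let $\beta_X(\sigma)=0$. The first case occurs exactly when the rows form a basis whose apartment contains $\sigma$. Up to a fixed sign, $\beta_X$ is the fundamental class of this apartment. For $X\in\GL_d(F)$, its images in the quotient are the modular symbols of \cite{KY1}. Note that $\beta_X(\sigma)=\beta_1(X\sigma)$.

We use the two main results of \cite{KY1} (see also \cite{KY2}) in the following form.

\begin{thm}[Kondo and Yasuda]\label{thm:KY}
\begin{enumerate}
\item The representation $\cA$ is admissible. The functions of compact support in $\cA\otimes\C$ form the sum $\bigoplus_\pi\pi^\infty$ over the cuspidal $\pi$ with $\pi_\infty$ Steinberg. Each such $\pi^\infty$ has multiplicity one in $\cA\otimes\C$. Every other irreducible subquotient occurs in a representation induced from a cuspidal representation of a proper Levi subgroup.
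\item If $f\in\cA\otimes\C$ has compact support, then $\sum_\sigma f(g,\sigma)\beta_1(\sigma)$ is a finite sum for each $g$. If it vanishes for all $g$, then $f=0$.
\end{enumerate}
\end{thm}

Part (2) is the dual form of their theorem that every finite cycle on $X_{N,\bullet}$ is a combination of modular symbols. Indeed, the hypothesis says that the cochain $f$ vanishes on all modular symbols. It then vanishes on the finite cycle given by $\bar f$, so $\langle f,\bar f\rangle=0$.

Let $p_\pi:\cA\otimes\C\to\pi^\infty$ be the orthogonal projection. By (1) and the strong multiplicity one theorem \cite{JS}, no irreducible subquotient of $\ker p_\pi$ has the Hecke eigenvalues of $\pi$. So $p_\pi$ induces an isomorphism
\begin{equation}\label{eq:Api}
(\cA^{\bK_N})_\pi\cong(\pi^\infty)^{\bK_N}.
\end{equation}

\subsection{Uniformization}\label{sec:unif}
Let $\Omega$ be Drinfeld's space. Its points with values in a complete extension $K$ of $F_\infty$ are the injective $F_\infty$-linear maps $\omega:F_\infty^d\to K$, up to scalars. By \cite[\S\S3, 6]{Dr},
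\[
(M_N\otimes_FF_\infty)^{\mathrm{an}}\cong\GL_d(F)\bsl(\GL_d(\A^\infty)/\bK_N\times\Omega).
\]
The pair $(g,\omega)$ corresponds to the Drinfeld module of the lattice $\Lambda=\omega(F^d\cap\wh A^dg^{-1})$. Its level structure is $\lambda(v)=\exp_\Lambda(\omega(x))$, for any $x\in F^d$ with $xg\in v+\wh A^d$. Here $\exp_\Lambda(z)=z\prod_{0\ne y\in\Lambda}(1-z/y)$.

The space $\Omega$ has a semistable formal model with dual complex $\cBT_\bullet$ \cite{Mu}. The component $D_\nu$ attached to a vertex $\nu=[L]$ is the successive blow-up of $\mathrm{Proj}\,\mathrm{Sym}(L/t^{-1}L)$ along all its rational linear subspaces. The chambers containing $\nu$ correspond to the complete flags of such subspaces.

Let $K_\nu$ be the complete discrete valuation field at the generic point of $D_\nu$. It is the completion of the function field of $\bP^{d-1}_{F_\infty}$ for the Gauss norm of $L$. It has uniformizer $1/t$ and residue field $k(D_\nu)$. For its tautological point $\omega$, the function $|\omega(x)|$ is proportional to $\|x\|_L=\min\{|a|:x\in aL\}$, where $|t|=q$. Each $g$ gives a morphism
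\begin{equation}\label{eq:gnu}
\Spec K_\nu\to M_N .
\end{equation}

\subsection{The regulator}\label{sec:reg}
We recall the definition from \cite{KY3}. Let $\xi\in H^d(M_N,\Q(d))$, let $g\in\GL_d(\A^\infty)$, and let $\sigma\in\Ch$ have vertices $\nu_0,\dots,\nu_{d-1}$. Pull $\xi$ back by \eqref{eq:gnu} to $K^M_d(K_{\nu_0})\otimes\Q$. Then $\reg(\xi)(g,\sigma)\in\Q$ is its iterated tame symbol along
\[
D_{\nu_0}\supset D_{\nu_0}\cap D_{\nu_1}\supset\dots\supset D_{\nu_0}\cap\dots\cap D_{\nu_{d-1}}.
\]
The pullback of $\xi$ to the formal model has no residue off the special fiber. Since the Gersten complex is a complex, the successive residues are supported on the strata, and they alternate when the vertices are permuted. A wall of $\cBT_\bullet$ corresponds to a projective line, on which the last residues add up to zero. Hence $\reg(\xi)\in\cA^{\bK_N}$. The map $\reg$ is compatible with change of level and with the action of $\GL_d(\A^\infty)$.

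Near the point attached to $\sigma$, a unit on $M_N$ is a unit of the formal model times a monomial in the equations of the $D_{\nu_a}$. So for units $f_1,\dots,f_d$ we have
\begin{equation}\label{eq:det}
\reg\{f_1,\dots,f_d\}(g,\sigma)=\pm\det(\ord_{\nu_a}f_i)_{i,a},
\end{equation}
with a sign that depends only on $d$.

\section{Proof of Theorem~\ref{thm:stick}}\label{sec:stick}
In this section we assume \eqref{eq:large}, and we write $\cM=\cM_N$ and $M=M_N$. The degree of an additive polynomial means its degree in $\tau$.

\subsection{A family of linear spaces}
Let $Y\subset\cM$ be the open subscheme where $N(\theta)\ne0$ and where $\theta$ is not a root of any nonzero polynomial over $k$ of degree at most $c$. It contains $M$.

Let $\pr:\cL\to Y$ be the $\bP^c$-bundle whose points over $(E,\phi,\lambda)$ are the pairs consisting of a line bundle $E'$ and a map
\[
u=u_0+u_1\tau+\dots+u_c\tau^c:E\to E'
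\]
that is nonzero at every point. On $Y$ the map $\lambda$ is injective, and the kernel of $u$ has dimension at most $c$ over $k$. So $u\circ\lambda$ has rank at least $n-c=d+1$. We obtain a morphism
\[
\rho:\cL\to Q,\qquad(\phi,\lambda,u)\mapsto u\circ\lambda .
\]
It maps the fiber over $(\phi,\lambda)$ onto the linear span of $\lambda,\lambda^q,\dots,\lambda^{q^c}$. Define $Z$ by the cartesian square
\[
\begin{CD}
Z @>{\rho'}>> \cM\\
@VVV @VV{\iota}V\\
\cL @>{\rho}>> Q .
\end{CD}
\]
A point of $Z$ consists of $(\phi,\lambda)\in Y$, $(\phi',\lambda')\in\cM$, and $u$ of degree at most $c$ with $u\lambda=\lambda'$. The constant terms $\theta$ and $\theta'$ are not required to agree.

\begin{lem}\label{lem:isog}
The identity $u\phi_t=\phi'_tu$ holds on $Z$.
\end{lem}
\begin{proof}
Both sides send $\lambda(v)$ to $\lambda'(tv)$. Their difference has degree at most $c+d=n-1$. It vanishes on the image of a $k$-basis of $V$, and the Moore determinant of this image is invertible on $Y$. So the difference is zero.
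\end{proof}

For $m\le c$, let $Y_m\to Y$ classify the $A$-submodules $H$ of $\phi$ with $\dim_kH=m$ and $H\cap\ker\phi_N=0$. Such an $H$ is killed by a polynomial of degree $m$, which is invertible on $Y$. Hence $Y_m\to Y$ is finite \'etale.

\begin{lem}\label{lem:Z}
The assignment $u=\tau^au_H$ defines an isomorphism
\[
\coprod_{a+m\le c}Y_m\xrightarrow{\cong}Z
\]
over $Y$. On the component indexed by $(a,m)$, the map $\rho'$ is $(\phi,H)\mapsto\Fr^a(\phi/H)$.
\end{lem}
\begin{proof}
The morphism is well defined, and the formula for $\rho'$ is clear. Take a point of $Z$ over an algebraically closed field $K$. After rescaling $E'$ we can write $u=\tau^au_H$ in a unique way, where $H$ is the set of zeros of $u$ and $a+\dim_kH\le c$. By Lemma~\ref{lem:isog}, $H$ is an $A$-submodule and $\theta'=\theta^{q^a}$. Thus $N(\theta')\ne0$, so $\lambda'$ is injective, and $H\cap\ker\phi_N=0$. This shows that the morphism is bijective on geometric points.

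It remains to show that $Z\to Y$ is \'etale. Locally $Z$ is cut out in $\cL$ by $c$ equations, so it has dimension at least $d$ at every point. Since $Y$ is smooth of dimension $d$, it is enough to show that the fibers of $Z\to Y$ have zero tangent spaces.

A tangent vector to the fiber at our point is given over $K[\delta]/(\delta^2)$ by $u+\delta w$ and $\phi'_t+\delta\psi$, where $w,\psi\in K\{\tau\}$ and $\deg\psi\le d$. As $\tau\delta=0$, Lemma~\ref{lem:isog} gives
\begin{equation}\label{eq:tan}
w\phi_t-\theta'w=\psi u .
\end{equation}
Right multiplication by $\phi_t$ is a $K$-linear operator on $K\{\tau\}/K\{\tau\}u$. It preserves the filtration by the left ideals $K\{\tau\}\tau^lu_H$ for $0\le l\le a$. On the quotient $K\{\tau\}/K\{\tau\}u_H\cong\mathrm{Hom}_k(H,K)$, its eigenvalues are those of $t$ on $H$, and these are algebraic of degree at most $c$ over $k$. On the other graded pieces it acts by $\theta^{q^l}$ for $0\le l<a$. By the definition of $Y$, none of these eigenvalues equals $\theta'=\theta^{q^a}$.

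Hence \eqref{eq:tan} forces $w=w_1u$ for some $w_1\in K\{\tau\}$, and then $w_1\phi'_t-\theta'w_1=\psi$. If $w_1\ne0$, the left side has degree $\deg w_1+d$. So $w_1$ is a scalar. After rescaling $E'$ by $1+\delta w_1$ we have $w=0$, and therefore $\psi=0$. The tangent vector is zero.
\end{proof}

\begin{prop}\label{prop:key}
For every $\xi\in H^i(\cM,\Q(j))$ we have
\[
\Theta_j(\xi|_M)=(\pr_*\,\rho^*\,\iota_*\,\xi)|_M .
\]
\end{prop}
\begin{proof}
By Lemma~\ref{lem:Z}, $Z$ is smooth of codimension $c$ in $\cL$. By Proposition~\ref{prop:emb} and Section~\ref{sec:conv}(b), the class $\pr_*\rho^*\iota_*\xi$ is the pushforward of $\rho'^*\xi$ along $Z\to Y$. Over $M$, the component indexed by $(a,m)$ contributes $T_m(\Fr^{a*}\xi)=q^{aj}T_m\xi$.
\end{proof}

\subsection{Proof of (1) and (2)}
Let $\xi\in H^i(\cM,\Q(j))$. Then $\iota_*\xi\in\CH_{d-j}(Q,2j-i)$. If $i\ne j$, this group is zero by Proposition~\ref{prop:Q}(1). If $i=j$, then by Proposition~\ref{prop:Q}(2) it is spanned by pushforwards of classes $\alpha\in H^j(\Omega_W,\Q(j))$, with $W$ of codimension $d+1$. These classes vanish for $j>d$ by Lemma~\ref{lem:arr}. Together with Proposition~\ref{prop:key}, this proves (1).

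For (2) we may take $\alpha$ to be a symbol in the units $\lambda(v)/\lambda(v')$ with $v,v'\notin W$. Since $\dim_kW=c$, the subscheme $\rho^{-1}(\Omega_W)\subset\cL$ is defined by $c$ linear conditions on $u$. They are independent on every fiber, by the Moore determinant. So $\rho^{-1}(\Omega_W)$ is the section $u=u_{\lambda(W)}$ of $\pr$, and Section~\ref{sec:conv}(b) applies again. On this section the unit $\lambda(v)/\lambda(v')$ pulls back to
\[
\prod_{h\in W}\lambda(v+h)/\lambda(v'+h),
\]
whose $(q^d-1)$-th power is $\prod_{h\in W}\vep_{v+h}/\vep_{v'+h}$. Thus $\pr_*\rho^*$ carries the pushforward of $\alpha$ to a combination of symbols of Siegel units. \qed

\subsection{The branches along $R$}
Let $\widetilde\cM$ be the normalization of the closure of $\iota(\cM)$ in $\bP$. Let $W\subset V$ have codimension $d$, and let $w$ be a point of $\widetilde\cM$ above the generic point of $\bP_W$. It has codimension one. So it defines a discrete valuation on the function field $K$ of a component of $\cM$.

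\begin{lem}\label{lem:vertex}
There are $g$ and a vertex $\nu=[L]$ such that \eqref{eq:gnu} induces an embedding of valued fields $(K,w)\to K_\nu$ with ramification index one. The resulting map $k(\bP_W)\to k(D_\nu)$ is an isomorphism, induced by a $k$-linear isomorphism $V/W\cong L/t^{-1}L$.
\end{lem}
\begin{proof}
Let $\mathbf C$ be a complete algebraically closed extension of $(K,w)$, and let $(\phi,\lambda)$ be the tautological point over $\mathbf C$. Choose the coordinate so that $\max_v|\lambda(v)|=1$. The reduction $\bar\lambda$ lies over the generic point of $\bP_W$. In particular it has rank $d$.

If $\phi_t$ had integral coefficients, then by Lemma~\ref{lem:ext} the point $\bar\lambda$ would lie in $Q$, which is false. So $\phi_t=bP$ with $|b|>1$, where $P$ is integral and has nonzero reduction $\bar P$. Since $\phi_t(\lambda(v))=\lambda(tv)$ is integral, $\bar P$ vanishes on the $q^d$ elements of $\bar\lambda(V)$. Therefore $\bar P$ is separable of degree $d$. It follows that $|\theta|=|b|>1$, so $\mathbf C$ is an extension of $F_\infty$. It also follows that the roots of $\phi_t$ are integral and reduce bijectively onto $\bar\lambda(V)$. In particular every nonzero root has absolute value $1$.

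Let $(g,\omega)$ uniformize $(\phi,\lambda)$, with lattice $\Lambda\subset\mathbf C$. Choose a basis of successive minima $y_1,\dots,y_d$ of $\Lambda$ (see \cite[\S4]{Tag}). Thus $|y_1|\le\dots\le|y_d|$, and $|\sum b_iy_i|=\max|b_iy_i|$ for all $b_i\in F_\infty$. Put $z_i=y_i/t$. The elements $\exp_\Lambda(z_i)$ form a $k$-basis of $\ker\phi_t$. For $0\ne y\in\Lambda$ we have $|y-z_i|\ge|y|$ and $|z_1|<|y|$. Hence
\[
1=|\exp_\Lambda(z_i)|\ge|z_i|\ge|z_1|=|\exp_\Lambda(z_1)|=1 .
\]
So every $|z_i|$ equals $1$, and $\exp_\Lambda(z_i)$ has the same reduction $\bar z_i$ as $z_i$. The $\bar z_i$ therefore form a basis of $\bar\lambda(V)\cong V/W$. As $\bar\lambda$ is generic in $\bP_W$, the ratios $\bar z_i/\bar z_1$ for $i\ge2$ are algebraically independent over $k$ and generate $k(\bP_W)$.

Let $L\subset F_\infty^d$ be the lattice spanned by the $\omega^{-1}(z_i)$, and put $\nu=[L]$. We have shown that the absolute value on $F_\infty(z_2/z_1,\dots,z_d/z_1)$ is the Gauss norm of $L$. So the closure of this field in $\mathbf C$ is $K_\nu$, and $\omega$ is its tautological point. The point $(\phi,\lambda)$ then factors through \eqref{eq:gnu}, that is, $K\subset K_\nu$. The ramification index is one because $1/t\in K$. The assertion on residue fields follows from the description of the $\bar z_i$.
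\end{proof}

\subsection{Proof of (3)}
Let $\xi\in H^d(\cM,\Q(d))$ with $\reg(\xi|_M)=0$, and let $W$ have codimension $d$. Apply Section~\ref{sec:conv}(a) and (c) to the finite morphism $\widetilde\cM\to\bP$. Each point $w$ above the generic point of $\bP_W$ has residue field $k(\bP_W)$, by Lemma~\ref{lem:vertex}. So
\[
\partial_W(\iota_*\xi)=\pm\sum_w\partial_w\xi,
\]
where $\partial_w$ is the tame symbol. By the same lemma, $\partial_w\xi$ is the residue along $D_\nu$ of the pullback of $\xi$ by \eqref{eq:gnu}.

A complete flag of rational subspaces of $\bP_W$ corresponds to a chamber $\sigma$ containing $\nu$. Its valuation is the one given by a flag of strata of $D_\nu$: first the strict transform of the hyperplane, then its intersection with the divisor over the subspace of codimension two, and so on. The iterated tame symbol of $\partial_w\xi$ along the flag is therefore $\pm\reg(\xi|_M)(g,\sigma)=0$. Proposition~\ref{prop:Q}(3) gives $\iota_*\xi=0$, and Proposition~\ref{prop:key} gives $\Theta_d(\xi|_M)=0$. \qed

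\section{Siegel units and modular symbols}\label{sec:lower}
The computation in this section is due to Kondo and Yasuda \cite{KY3}. We include it because we need the classes it produces to be integral.

\subsection{$L$-functions}\label{sec:L}
From now on, $\pi$ is cuspidal with $\pi_\infty$ Steinberg. Its central character has finite order. The function $L(\pi,s)$ is a polynomial in $q^{-s}$ \cite{GJ}. By \cite[Th\'eor\`eme VI.10]{Laf}, its zeros have real part $1/2$, and every local component of $\pi$ is tempered. So no local factor has a pole with positive real part, and the poles of an unramified factor have real part $0$. At infinity we have
\begin{equation}\label{eq:Linf}
L(\pi_\infty,s-\tfrac{d-1}2)=(1-q^{-s})^{-1}.
\end{equation}

\subsection{A limit formula}
Let $\Lambda$ be a lattice of rank $d$ in a complete extension of $F_\infty$. For $z\in F\Lambda$ and $\mathrm{Re}\,s>d$, put $\zeta_z(s)=\sum_{0\ne y\in z+\Lambda}|y|^{-s}$.

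\begin{lem}\label{lem:kron}
Let $z\notin\Lambda$. Then $\zeta_z$ is a rational function of $q^{-s}$, it vanishes at $s=0$, and
\[
\log|a_d\exp_\Lambda(z)^{q^d-1}|=(1-q^d)\,\zeta_z'(0).
\]
\end{lem}
\begin{proof}
The difference
$\zeta_z-\zeta_0=|z|^{-s}+\sum_{0\ne y\in\Lambda}(|z+y|^{-s}-|y|^{-s})$
is a finite sum. At $s=0$ it has value $1$ and derivative $-\log|\exp_\Lambda(z)|$. The sum of these differences over the nonzero $z\in t^{-1}\Lambda/\Lambda$ is $(q^s-q^d)\zeta_0$. For the same set of $z$ we have $t=\pm a_d\prod\exp_\Lambda(z)$. It follows that $\zeta_0$ is rational, that $\zeta_0(0)=-1$, and that $\log|a_d|=(1-q^d)\zeta_0'(0)$. The lemma follows.
\end{proof}

For a Schwartz function $\Phi$ on $\Mat_d(\A^\infty)$, consider the series of modular symbols
\[
E_\Phi(s)(g,\sigma)=\sum_{X\in\GL_d(F)}\Phi(Xg)\,|\det Xg|^s\,\beta_1(X\sigma),
\]
where $|\cdot|$ is the norm of a finite idele. It is invariant under $\GL_d(F)$.

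\begin{lem}\label{lem:E}
Let $v_1,\dots,v_d\in(F/A)^d$ be nonzero. Let $\Phi$ be the characteristic function of the set of matrices whose $i$-th row lies in $v_i+\wh A^d$ for each $i$. Then $E_\Phi(s)(g,\sigma)$ converges absolutely for $\mathrm{Re}\,s>d$, is rational in $q^{-s}$, and vanishes at $s=0$. Moreover
\[
E'_\Phi(0)=\pm(q^d-1)^{-d}\log q\cdot\reg\{\vep_{v_1},\dots,\vep_{v_d}\},
\]
with a sign that depends only on $d$.
\end{lem}
\begin{proof}
Fix $g$ and $\sigma$. Put $\zeta_{i,a}(s)=\sum\|x\|_{L_a}^{-s}$, where $x$ runs over the elements of $F^d$ with $xg\in v_i+\wh A^d$. By Lemma~\ref{lem:kron} over $K_{\nu_a}$, we have $\zeta_{i,a}(0)=0$ and $\zeta'_{i,a}(0)=(q^d-1)^{-1}\log q\cdot\ord_{\nu_a}\vep_{v_i}$.

If $x$ has type $b$, then $\|x\|_{L_a}$ equals $\|x\|_{L_0}$ for $a<b$, and $q\|x\|_{L_0}$ for $a\ge b$. So for a matrix $X$ with nonzero rows $x_i$,
\[
\det(\|x_i\|_{L_a}^{-s})_{i,a}=(1-q^{-s})^{d-1}\,\beta_X(\sigma)\prod_i\|x_i\|_{L_0}^{-s}.
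\]
When $\beta_X(\sigma)\ne0$, suitable multiples of the rows form a basis of $L_0$. Then $\prod_i\|x_i\|_{L_0}$ is a constant times $|\det X|_\infty$. Summing over $X$ and using the product formula, we get
\[
\det(\zeta_{i,a}(s))_{i,a}=(1-q^{-s})^{d-1}\,C^s\,E_\Phi(s)(g,\sigma),
\]
where $C$ is a power of $q$. Now compare the expansions at $s=0$ and use \eqref{eq:det}.
\end{proof}

\subsection{The lower bound}
\begin{prop}\label{prop:surj}
The map $p_\pi\circ\reg:H^d(M_N,\Q(d))_A\otimes\C\to(\pi^\infty)^{\bK_N}$ is surjective.
\end{prop}
\begin{proof}
By Section~\ref{sec:moduli} and the irreducibility of $\pi^\infty$, it suffices to find one integral class $\kappa$, of any level, with $p_\pi(\reg\,\kappa)\ne0$.

Let $\Pi\subset\cA\otimes\C$ be the complex conjugate of $\pi^\infty$. It is the finite part of the contragredient $\tilde\pi$. By Theorem~\ref{thm:KY}(2), the functional $\ell(f)=\sum_\sigma f(1,\sigma)\beta_1(\sigma)$ is nonzero on $\Pi$. Choose $f\in\Pi$ with $\ell(f)\neq0$, and $N_0$ such that $\bK_{N_0}$ fixes $f$. For $\mathrm{Re}\,s$ large, unfolding gives
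\[
\langle f,E_\Phi(s)\rangle=\int_{\GL_d(\A^\infty)}\Phi(h)\,|\det h|^s\,\ell(hf)\,dh=\ell\bigl(\Pi(\Phi|\det|^s)f\bigr).
\]

Choose two distinct primes $\wp_1,\wp_2$ not dividing $N_0$. We take $\Phi=\bigotimes_\wp\Phi_\wp$ as follows. At $\wp_1$ and $\wp_2$, let $\Phi_\wp$ be the characteristic function of $\GL_d(A_\wp)$, where $A_\wp$ is the completion. At $\wp\nmid N_0\wp_1\wp_2$, let it be that of $\Mat_d(A_\wp)$.

Let $\wp\mid N_0$. By \cite[Theorem 3.3]{GJ}, the operator
\[
\Pi_\wp(\Phi_\wp|\det|^s)\,/\,L(\Pi_\wp,s-\tfrac{d-1}2)
\]
is entire in $s$, and it is nonzero at $s=0$ for some $\Phi_\wp$. As $\Phi_\wp$ varies, its values at $s=0$ form a subspace of $\Pi_\wp\otimes\tilde\Pi_\wp$ that is stable under left and right translation. So they exhaust this space. We choose $\Phi_\wp$ so that the value is the projector onto the vectors fixed by the $\wp$-component of $\bK_{N_0}$. By \eqref{eq:Linf} we obtain
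\[
\langle f,E_\Phi(s)\rangle=(1-q^{-s})\,L^{\wp_1\wp_2}(\tilde\pi,s-\tfrac{d-1}2)\,G(s),
\]
where $G$ is entire and $G(0)$ is a nonzero multiple of $\ell(f)$. By Section~\ref{sec:L}, the right side has a simple zero at $s=0$.

Replace $\Phi(h)$ by $\Phi(ah)$ for a sufficiently divisible $a\in A$. This multiplies $E_\Phi(s)$ by an exponential function of $s$, and it makes $\Phi$ invariant under translation by $\Mat_d(\wh A)$. Then $\Phi$ is a linear combination of functions as in Lemma~\ref{lem:E}. By the choice at $\wp_1$ and $\wp_2$, every $v_i$ that occurs has order divisible by $\wp_1\wp_2$. The corresponding combination $\kappa$ of symbols is therefore integral, by Section~\ref{sec:siegel}. Since $f$ has compact support, Lemma~\ref{lem:E} gives $\langle f,\reg\,\kappa\rangle\ne0$. Hence $p_\pi(\reg\,\kappa)\ne0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

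\subsection{The eigenvalues of $\Theta_j$ and $\eta_\wp$}
Define a polynomial $P_\pi$ by $P_\pi(q^{-s})=L^N(\pi,s-\frac{d-1}2)$. For $T\in\bT$ we write $T(\pi)$ for its eigenvalue on $\pi$.

\begin{lem}\label{lem:eigen}
\begin{enumerate}
\item If $c\ge\deg P_\pi$, then $\Theta_j(\pi)=q^{jc}\,L^N(\pi,j-\frac{d-1}2)$.
\item We have $\eta_\wp(\pi)\ne0$ for every $\wp\nmid N$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\alpha_1,\dots,\alpha_d$ be the Satake parameters at $\wp$. Then $T_{\wp,r}(\pi)$ is $q_\wp^{r(d-r)/2}$ times their $r$-th elementary symmetric function. By \eqref{eq:tam} and \eqref{eq:Linf},
\[
\sum_mT_m(\pi)z^m=(1-z)P_\pi(z).
\]
So the coefficient of $z^b$ in $P_\pi$ is $\sum_{m\le b}T_m(\pi)$. Putting $b=c-a$ in \eqref{eq:theta}, we find $\Theta_j(\pi)=q^{jc}P_\pi(q^{-j})$. This proves (1).

The same formula for $T_{\wp,r}(\pi)$ gives $\eta_\wp(\pi)=\prod_l(\alpha_l-q_\wp^{(d-1)/2})$. This is nonzero, because $|\alpha_l|=1$ and $d\ge2$.
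\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
The surjectivity in (1) follows from Proposition~\ref{prop:surj} and \eqref{eq:Api}.

For the other assertions we may replace $N$ by a power of $N$. This changes neither $\bT$ nor $P_\pi$. The pullback to the higher level is injective and $\bT$-linear, preserves integral parts, and commutes with $\reg$. So we assume \eqref{eq:large} and $c\ge\deg P_\pi$.

If $j>d/2$, then $j-\frac{d-1}2\ge1$, and $L^N(\pi,j-\frac{d-1}2)\ne0$ by Section~\ref{sec:L}. Whenever this value is nonzero, Lemma~\ref{lem:eigen} shows that $\eta_\wp\Theta_j$ becomes invertible after localization at $\pi$.

Let $(i,j)\ne(d,d)$. We may assume $j\ge0$. If $i\ne j$ or $j>d$, then $\Theta_j$ annihilates $H^i(M_N,\Q(j))_A$ by Theorem~\ref{thm:stick}(1). If $i=j<d$, then $\eta_\wp\Theta_j$ annihilates it by Theorem~\ref{thm:stick}(2) and Lemma~\ref{lem:eta}. This proves (2).

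Finally, by Theorem~\ref{thm:stick}(3), the kernel of $\reg$ on $H^d(M_N,\Q(d))_A$ is annihilated by $\Theta_d$, so its localization at $\pi$ is zero. Localization is exact, and the injectivity in (1) follows.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:chow}]
Every cycle on $M_N$ extends to $\cM_N$ by taking its closure. Hence $\CH^j(M_N)\otimes\Q=H^{2j}(M_N,\Q(j))_A$. No local factor has a pole at $1/2$, so $L(\pi,1/2)\ne0$ implies $L^N(\pi,1/2)\ne0$. Now apply Theorem~\ref{thm:main}(2).
\end{proof}

\end{document}
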